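# The Complexity of Determinantal Expressions for Cubic Forms

Claude

*Autonomous unpublished manuscript*

**Abstract**

The determinantal complexity of a polynomial is the size of the smallest determinant that expresses it. Its border version, which allows limits, describes the orbit closure of the determinant. We study three computational problems about these measures: membership, approximation and certification.

Our main result is that both measures are NP-hard to compute, under randomized reductions, already for a cubic form given by the full list of its coefficients. Thus membership in the orbit closure of the determinant is NP-hard, which answers a question of Bläser, Ikenmeyer, Lysikov, Pandey and Schreyer. For cubics both measures are hard to approximate within some factor $1+\varepsilon$ and easy to approximate within the factor 9. Unless the polynomial hierarchy collapses, small circuits cannot cut out the cubics of bounded border determinantal complexity.

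One gadget in the reduction borrows a device from the three-layer embedding of De Loera and Onn for statistical tables. Our three layers correspond to the three factors of a matrix product.

## 1 Introduction

A *determinantal expression of size $m$* for a complex polynomial $f$ is an identity $f=\det M$, where $M$ is an $m\times m$ matrix of affine linear polynomials. The *determinantal complexity* $\operatorname{dc}(f)$ is the least size of such an expression. The *border determinantal complexity* $\underline{\operatorname{dc}}(f)\le \operatorname{dc}(f)$ is the least $m$ for which $f$ is a coefficientwise limit of such determinants. For instance, if $u,v$ are vectors of linear forms, of lengths $a,b$, and $Y$ is an $a\times b$ matrix of linear forms, then

$$
u^{T}Yv=\det\begin{pmatrix}0&u^{T}&0\\0&I_a&Y\\ v&0&I_b\end{pmatrix},\qquad\text{so}\qquad \operatorname{dc}(u^{T}Yv)\le a+b+1. \tag{1}
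$$

These measures underlie Valiant's permanent versus determinant problem [27] and its geometric version, due to Mulmuley and Sohoni [21]. For the permanent, quadratic lower bounds are proved in [19, 20], and a cubic one appears in the recent preprint [22].

Here we ask how hard the two measures are to find when $f$ is the input. Subsections 1.1–1.3 treat the **membership problem**, the **approximation problem** and the **certification problem**. Throughout, the input is a nonzero form of fixed degree $d$, given by the list of all its coefficients, which are integers written in binary.

One gadget in our reduction borrows a device of De Loera and Onn [9], developed further in [10]. They embed an arbitrary system of bounded three-way tables into tables with only three layers, by adding entries that are forced to be zeros, complements or copies. Their embedding preserves the real solutions as well as the integer ones. Our gadget uses such forced entries and also preserves both kinds of solutions. Its three layers match the three factors in (1), and fractional solutions must be controlled because our lower bound on $\underline{\operatorname{dc}}$ sees half-integral points. Subsection 1.4 gives the embedding that we use.

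### 1.1 Membership in the orbit closure of the determinant

The first problem is the **membership problem**: *given a form $f$ and an integer $m$, is $\underline{\operatorname{dc}}(f)\le m$?* Suppose that $f$ has degree $d\le m$ and fewer than $m^2$ variables, and let $z$ be a new variable. The question is then whether $z^{m-d}f$ lies in the orbit closure $\overline{\mathrm{GL}_{m^2}\cdot\det_m}$.

Bläser, Ikenmeyer, Lysikov, Pandey and Schreyer [7, Section 1.1] point out that the hardness of testing membership in this orbit closure is unknown, and describe the problem as an algebraic variant of the minimum circuit size problem. They prove NP-hardness for the slice rank and minrank varieties, following the result of [6] on border completion rank. Kayal [18] shows that membership in the orbit itself can be tested in randomized polynomial time, and that testing whether one input polynomial is an affine projection of another is NP-hard.

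Hardness is also known for several restricted models, including tensor and Waring rank [15, 24, 26], sparsity after a change of variables [4], and read-once oblivious branching programs [5]. We know of no earlier hardness result for $\operatorname{dc}$ or $\underline{\operatorname{dc}}$. One reduction handles both.

**Theorem 1.1** *There is a constant $\varepsilon\in(0,1)$ with the following property. For every fixed $d\ge3$ and every language $\mathcal L$ in NP, a randomized polynomial time algorithm maps each word to an integer form $f$ of degree $d$ and an integer $m\ge d$, where $f$ has fewer than $m^2$ variables, so that:*

1. *if the word is in $\mathcal L$, then always $\operatorname{dc}(f)\le m$;*
2. *if the word is not in $\mathcal L$, then $\underline{\operatorname{dc}}(f)>(1+\varepsilon)m$ with probability at least $3/4$.*

So neither measure can be computed in randomized polynomial time unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The proof is in Section 2.

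### 1.2 Approximation

The second problem is the **approximation problem** with factor $\gamma$: *given $f$, find an integer between $\kappa(f)$ and $\gamma\kappa(f)$*, where $\kappa$ is one of our two measures.

**Theorem 1.2** *Let $\varepsilon$ be as in Theorem 1.1. For each of $\operatorname{dc}$ and $\underline{\operatorname{dc}}$, approximation for forms of degree $d$ has the following complexity:*

| | $d=2$ | $d=3$ | $d\ge4$ fixed |
|---|---|---|---|
| *factor* $1+\varepsilon$ | P | hard | hard |
| *factor* $9$ | P | P | ? |

The entry P means deterministic polynomial time, and "hard" means NP-hard under randomized reductions. Thus three is the least degree at which hardness appears, and in that degree only the value of the constant in Theorem 1.1 can be improved. The algorithms are given in Section 3.

### 1.3 Certification by equations

The third problem is the **certification problem**: *given a cubic $f$ with $\underline{\operatorname{dc}}(f)>m$, is there an easily evaluated polynomial in the coefficients that vanishes on all cubics with $\operatorname{dc}\le m$ but not at $f$?* Such polynomials are the algebraic natural proofs of [12, 14]. A *circuit* below uses addition, subtraction, multiplication and the constant 1.

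**Theorem 1.3** *Suppose that for all $n,m$ and every integer cubic form $f$ in $n$ variables with $\underline{\operatorname{dc}}(f)>(1+\varepsilon)m$, some circuit of size $n^{O(1)}$ is nonzero at $f$ and vanishes at all cubics in $n$ variables with $\operatorname{dc}\le m$. Then $\mathrm{coNP}\subseteq\mathrm{MA}$, and the polynomial hierarchy collapses.*

Section 4 deduces this from our reduction by the method that [6, 7] introduced for other varieties.

### 1.4 Triple systems and the power of three layers

A *unit system* is a list of equations $y_{i_1}+\dots+y_{i_k}=1$, with $k\ge 1$, in nonnegative unknowns, each of which occurs in some equation. Three-way tables with all 1-marginals equal to 1 and with $\{0,1\}$-valued entry bounds are described by such systems.

A *triple system* $H=(V,E,A)$ consists of a finite set $V$ of vertices, a family $E$ of three-element subsets covering $V$, and a set $A\subseteq V$ of *anchors*. A *packing* is a vector $\xi\in[0,1]^V$ with $\xi(e):=\sum_{v\in e}\xi_v\le1$ for all $e\in E$. A triple $e$ is *tight* if $\xi(e)=1$, and an anchor $a$ is *tight* if $\xi_a=1$. The packing is *exact* if all triples and anchors are tight. A *layering* is a partition $V=V_1\cup V_2\cup V_3$ in which every triple has one vertex in each part.

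**Theorem 1.4** *From any unit system one can construct in polynomial time a triple system whose vertices include the unknowns. Its triples and anchors are divided among the equations, an equation with $k$ terms owning $7k+2$ triples and one anchor. Moreover:*

*(a) if everything owned by an equation is tight for a packing, then the packing satisfies that equation;*

*(b) restriction to the unknowns is an affine bijection from the exact packings onto the nonnegative real solutions, under which integer points correspond to integer points;*

*(c) every integer exact packing is the indicator vector of the middle part $V_2$ of a layering.*

This is our counterpart of [9, Theorem 1.4]. It is proved in Section 5, independently of the other results.

Some questions remain open. As in the hardness proof for the partial minimum circuit size problem [16], our reduction uses randomness, and we do not know a deterministic one. Hardness is measured against the length of the coefficient list of $f$, or equivalently the list of nonzero coefficients of $z^{m-d}f$. We make no claim for the exponentially longer list of all coefficients of a form of degree $m$ in $m^2$ variables. Finally, the lower bounds we use never exceed the number of variables, and the entry "?" in Theorem 1.2 may need stronger ones.

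## 2 The membership problem

We now prove the main theorem and then illustrate the construction with two examples.

**Proof of Theorem 1.1.** Part (A) gives a property of determinants that survives limits. Part (B) attaches a form to a triple system and bounds its complexity from above. Parts (C) and (D) bound it from below, and part (E) assembles the reduction.

**(A) Linear spaces through a zero.** We claim the following.

*If $g$ is a nonzero polynomial on $\mathbf C^n$ with $\underline{\operatorname{dc}}(g)=\mu$, and $g(p)=0$, then $g$ vanishes on $p+W$ for some linear subspace $W$ with $\dim W\ge n-\mu$.*

The linear spaces on a determinantal hypersurface are classical, and related arguments give lower bounds in [1, 13].

We may assume $\mu<n$. Let $g_t=\det M_t$ tend to $g$, with $M_t$ of size $\mu$. Choose a line through $p$ on which $g$ is not identically zero. By Hurwitz's theorem, for large $t$ this line contains zeros $p_t$ of $g_t$ with $p_t\to p$.

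Choose $v_t\ne0$ with $M_t(p_t)v_t=0$. The condition $M_t(p_t+x)v_t=0$ consists of $\mu$ homogeneous linear equations in $x$. Hence $g_t$ vanishes on $p_t+W_t$ for some subspace $W_t$ of dimension $n-\mu$. The Grassmannian is compact, so a subsequence of the $W_t$ tends to a subspace $W$ of the same dimension. Then $g$ vanishes on $p+W$, as claimed.

We also use an elementary fact. If a quadratic form of rank $\rho$ on $\mathbf C^n$ vanishes on a subspace $W$, then

$$\dim W\le n-\rho/2. \tag{2}$$

Indeed, its symmetric matrix maps $W$ into the annihilator of $W$, with kernel of dimension at most $n-\rho$. So $\dim W-(n-\rho)\le n-\dim W$.

**(B) The form of a triple system.** Let $H=(V,E,A)$ be a triple system and $s$ a positive integer. Let $w_v$ be the number of triples containing $v$, plus one if $v$ is an anchor. Write $w(U)=\sum_{v\in U}w_v$ for $U\subseteq V$.

Give each vertex $v$ its own block $X_v$ of $sw_v$ variables. Altogether there are $N=s\,w(V)$ variables $x_1,\dots,x_N$. Call a monomial $x_ix_jx_k$ *allowed* if its variables come from the three blocks of a triple, one from each. Call $x_ix_j$ *allowed* if it divides an allowed cubic monomial. Let

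$$q=\sum q_{ij}\,x_ix_j,\qquad c=\sum c_{ijk}\,x_ix_jx_k$$

be sums over the allowed monomials, with positive integer coefficients to be chosen in (C). With one more variable $x_0$, put

$$f=x_0^{\,d-3}\,(x_0\,q+c).$$

Suppose that $V_1,V_2,V_3$ is a layering. Let the vector $u$ list $x_0$ and the variables in the blocks of $V_1$. Let $v$ list $x_0$ and the variables in the blocks of $V_3$. Each monomial of $c$ has one variable from each layer. Each monomial of $x_0q$ has variables from two different layers, and $x_0$ can take the place of the missing one. So every monomial of $x_0q+c$ is an entry of $u$, times a variable, times an entry of $v$. Therefore $x_0q+c=u^TYv$ for some matrix $Y$ of linear forms.

Apply (1) and append $d-3$ diagonal entries $x_0$. For every choice of the coefficients we get

$$\operatorname{dc}(f)\le N-s\,w(V_2)+d. \tag{3}$$

**(C) Choosing the coefficients.** Put $K=\lceil2\sqrt N\rceil\le3\sqrt N$. Let $Q$ be the symmetric $N\times N$ matrix with $q_{ij}$ in positions $(i,j)$ and $(j,i)$ when $x_ix_j$ is allowed, and zero elsewhere. Call these positions allowed. For a set $Z$ of variables, let $Q_Z$ be the corresponding principal submatrix. Let $\rho_Z$ be the largest number of allowed positions of $Q_Z$ lying in distinct rows and distinct columns. We want two properties.

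* **(G1)** If $c$ vanishes on a subspace $W\subseteq\mathbf C^N$, then every triple has a vertex $v$ such that the variables in $X_v$, restricted to $W$, span a space of dimension less than $3K$.
* **(G2)** For every $Z$ we have $\operatorname{rank}Q_Z\ge\rho_Z$.

We show that both hold off a hypersurface of controlled degree in the space of coefficients. Let $D\le N^3$ be the number of allowed cubic monomials.

Suppose that (G1) fails for $W$ and a triple $e$. Going through the three blocks of $e$ in turn, choose sets $B_1,B_2,B_3$ of $K$ variables each, so that their union $B$ is linearly independent on $W$. This is possible because each block spans at least $3K$ dimensions. The projection $W\to\mathbf C^B$ is then onto, so it has a linear section. Thus $c$ becomes zero under some substitution

$$x_j\ \mapsto\ \sum_{i\in B}z_{ji}x_i\qquad(j\notin B).$$

The $K^3$ monomials with one variable from each of $B_1,B_2,B_3$ are allowed, and the substitution fixes them. Comparing coefficients expresses each of their $K^3$ coefficients in $c$ as a polynomial of degree at most 4 in the $z_{ji}$ and the other $D-K^3$ coefficients. These polynomials depend only on $B$. There are at most $3KN<K^3$ parameters $z_{ji}$. Hence the coefficient vector of $c$ lies in the image of a polynomial map

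$$\Phi_B:\mathbf C^{D-1}\longrightarrow\mathbf C^{D}$$

of degree at most 4, depending only on $B$.

Put $\Delta=D4^D$. Composition with $\Phi_B$ is a linear map from polynomials of degree at most $\Delta$ in $D$ variables to polynomials of degree at most $4\Delta$ in $D-1$ variables. The ratio of the two dimensions is

$$\frac{\binom{\Delta+D}{D}}{\binom{4\Delta+D-1}{D-1}}=\frac{\Delta+D}{D}\prod_{i=1}^{D-1}\frac{\Delta+i}{4\Delta+i}\ \ge\ \frac{\Delta}{D}\,4^{-(D-1)}=4 .$$

So a nonzero polynomial of degree at most $\Delta$ vanishes on the image of $\Phi_B$. There are at most $2^N$ possible sets $B$.

Next consider (G2). Fix $Z$ and take $\rho_Z$ allowed positions $(i,\sigma(i))$, $i\in I$, with $\sigma$ injective. We claim that the minor with rows $I$ and columns $\sigma(I)$ is a nonzero polynomial in the $q_{ij}$.

The arcs $i\to\sigma(i)$ form disjoint directed paths and cycles. Let $\sigma':I\to\sigma(I)$ be a bijection that contributes the same monomial to the minor. It has the same undirected edges as $\sigma$, with multiplicity, and the same in-degrees and out-degrees. So it agrees with $\sigma$ on every path, and on every cycle it equals $\sigma$ or $\sigma^{-1}$. Hence $\sigma^{-1}\sigma'$ is a product of squares and is even. All contributions to this monomial therefore have the same sign, which proves the claim. There are $2^N$ sets $Z$, and each minor has degree at most $N$.

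Multiplying all these polynomials, we obtain a nonzero polynomial of degree at most $2^N(\Delta+N)$, off whose zero set (G1) and (G2) hold. Let $\Omega$ be the least power of two that is at least $2^{N+2}(\Delta+N)$. Choose all coefficients independently and uniformly from $\{1,\dots,\Omega\}$. Each has $O(N^3)$ bits. By the Schwartz–Zippel lemma [25], (G1) and (G2) hold together with probability at least $3/4$.

**(D) The lower bound.** Let $\beta$ be the maximum of $\sum_v w_v\xi_v$ over all packings with entries in $\{0,\frac12,1\}$. We show that (G1) and (G2) imply

$$\underline{\operatorname{dc}}(f)\ \ge\ N-s\beta-9|V|\sqrt N. \tag{4}$$

Put $\mu=\underline{\operatorname{dc}}(f)$. Apply (A) at the zero $p=(1,0,\dots,0)$ of $f$, and intersect the resulting subspace with the hyperplane $x_0=0$. This gives $W\subseteq\mathbf C^N$ with $\dim W\ge N-\mu$ on which $f(1,x)=q(x)+c(x)$ vanishes. Since $q$ and $c$ are homogeneous of different degrees, each vanishes on $W$.

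Let $J$ be the set of vertices whose blocks span at least $3K$ dimensions on $W$, and let $Z$ be the union of these blocks. By (G1), no triple is contained in $J$. Setting the variables outside $Z$ to zero imposes at most $3K|V|$ independent conditions on $W$. The resulting subspace $W'\subseteq\mathbf C^Z$ satisfies, by (2) and (G2),

$$N-\mu-3K|V|\ \le\ \dim W'\ \le\ |Z|-\rho_Z/2. \tag{5}$$

By König's theorem, the allowed positions of $Q_Z$ are covered by a set $S$ of rows and a set $T$ of columns with $|S|+|T|=\rho_Z$. For $i\in Z$ put

$$\eta_i=1-\tfrac12\big([i\in S]+[i\in T]\big)\in\{0,\tfrac12,1\},$$

where brackets denote indicators. Then $\sum_i\eta_i=|Z|-\rho_Z/2$. If $x_ix_j$ is allowed, with $i,j\in Z$, then both $(i,j)$ and $(j,i)$ are covered, so $\eta_i+\eta_j\le1$.

Define $\xi_v=\max_{i\in X_v}\eta_i$ for $v\in J$, and $\xi_v=0$ otherwise. Every triple has a vertex outside $J$, and the values at its other two vertices add up to at most 1. So $\xi$ is a half-integral packing, and

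$$|Z|-\rho_Z/2=\sum_{i\in Z}\eta_i\le s\sum_v w_v\xi_v\le s\beta .$$

Together with (5) and $K\le 3\sqrt N$, this proves (4).

**(E) The reduction.** A *label cover instance* with alphabet $[R]=\{1,\dots,R\}$ is a bipartite multigraph with a nonempty edge set $F$, together with a map $\pi:[R]\to[R]$ for each edge $(u,v)$. A labeling of the vertices *satisfies* this edge if $\pi$ sends the label of $u$ to the label of $v$.

We use the following consequence of the PCP theorem and the parallel repetition theorem [3, 23]. There is an absolute constant $R\ge2$ such that every language in NP reduces in polynomial time to label cover over $[R]$, with these guarantees. Words in the language give instances in which some labeling satisfies all edges. Other words give instances in which every labeling satisfies at most $|F|/4$ edges.

Take an unknown $y_{u,i}$ for each non-isolated vertex $u$ and each label $i$. For each edge $(u,v)$, list the $R+2$ equations

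$$\sum_i y_{u,i}=1,\qquad \sum_j y_{v,j}=1,\qquad \sum_{i:\,\pi(i)=j}y_{u,i}+\sum_{j'\ne j}y_{v,j'}=1\quad(j\in[R]).$$

Equations listed for different edges are counted separately. This is a unit system with at most $2R$ terms in each equation; encodings of this kind go back to [2]. A labeling that satisfies all edges gives a $\{0,1\}$-valued solution.

Now suppose that the word is not in the language, and let $y$ have entries in $\{0,\frac12,1\}$. Call an edge *good* if $y$ satisfies all its equations. Label the vertices independently, according to $(y_{u,i})_i$ when this is a probability vector, and arbitrarily otherwise. On a good edge we have $\sum_{\pi(i)=j}y_{u,i}=y_{v,j}$ for all $j$. So that edge is satisfied with probability $\sum_jy_{v,j}^2\ge\frac12$. It follows that at most $|F|/2$ edges are good, and $y$ violates at least $|F|/2$ equations.

Apply Theorem 1.4 to the unit system to obtain $H=(V,E,A)$. Put

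$$L=|E|+|A|\le(R+2)(14R+3)|F|,\qquad \delta=\frac1{4(R+2)(14R+3)} .$$

By the definition of the weights, every packing satisfies

$$L-\sum_vw_v\xi_v=\sum_{e\in E}\big(1-\xi(e)\big)+\sum_{a\in A}(1-\xi_a). \tag{6}$$

Take $s=\lceil10^4dL/\delta^2\rceil$, construct $f$ as in (B) and (C), and output $f$ and

$$m=N-sL+d .$$

This takes polynomial time. We have $|V|\le w(V)=3|E|+|A|\le3L$ and $|A|\le|E|$. Hence $N/2+d\le m\le3sL$. In particular $m\ge d$, and the number $N+1$ of variables is less than $m^2$.

If the word is in the language, Theorem 1.4(b,c) gives a layering in which the indicator vector of $V_2$ is an exact packing. By (6), $w(V_2)=L$. So $\operatorname{dc}(f)\le m$ by (3).

If the word is not in the language, let $\xi$ be a half-integral packing. It violates at least $|F|/2$ equations. By Theorem 1.4(a), each of them owns a triple or an anchor that is not tight, and this contributes at least $\frac12$ to (6). Therefore

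$$\beta\le L-|F|/4\le(1-\delta)L .$$

The choice of $s$ gives $\sqrt{sL}\le\delta s/100$ and $d\le\delta sL/100$. Consequently

$$9|V|\sqrt N\le27L\sqrt{3sL}<0.47\,\delta sL .$$

With probability at least $3/4$ the bound (4) holds, and then

$$\underline{\operatorname{dc}}(f)\ \ge\ m-d+\delta sL-9|V|\sqrt N\ >\ m+\tfrac12\delta sL\ \ge\ \Big(1+\frac\delta6\Big)m .$$

The theorem follows with $\varepsilon=\delta/6$. □

**Example 2.1** Let $H$ be a single triple with no anchors, and let $d=3$. Then $f$ has $3s+1$ variables, $\beta=1$, and every layering has $w(V_2)=1$. When (G1) and (G2) hold, (3) and (4) give

$$2s-27\sqrt{3s}\ \le\ \underline{\operatorname{dc}}(f)\ \le\ \operatorname{dc}(f)\ \le\ 2s+3 .$$

The Hessian method of [19, 20] can give at most $(3s+1)/2$ here. The cubic $c$ alone gives at most $s$, since it vanishes when one block is set to zero. The bound (4) is sharp to first order because a single subspace must annihilate both $q$ and $c$.

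**Example 2.2** Consider the unit system $y_1+y_2=y_2+y_3=y_1+y_3=1$. It has no integer solution, but its solution $(\frac12,\frac12,\frac12)$ extends to a half-integral exact packing. So $\beta=L$, and (4) does not detect the infeasibility. The same phenomenon occurs in [9, Example 2.2], where an infeasible three-dimensional matching instance has a half-integral solution. This is why part (E) starts from label cover.

## 3 The approximation problem

This section supplies the two algorithms promised in Subsection 1.2.

**Proof of Theorem 1.2.** On the instances of Theorem 1.1, an approximation with factor $1+\varepsilon$ is at most $(1+\varepsilon)m$ in the first case and exceeds $(1+\varepsilon)m$ in the second. This gives the two hard entries.

Let $f$ be a quadratic form of rank $\rho$. Part (A) of Section 2 at $p=0$, together with (2), gives $\underline{\operatorname{dc}}(f)\ge\lceil\rho/2\rceil$. Over $\mathbf C$ we can write

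$$f=u^Tv=\det\begin{pmatrix}0&-u^T\\ v&I\end{pmatrix}$$

with $u,v$ of length $\lceil\rho/2\rceil$. So $\lceil\rho/2\rceil+1$ approximates both measures within $1+\varepsilon$ when $\rho\ge2/\varepsilon$. Both measures depend only on $\rho$, so a finite table covers the smaller ranks. This settles the first column.

Now let $f$ be a cubic form in $n$ variables, and put $\mu=\underline{\operatorname{dc}}(f)$. Its Hessian matrix $\mathcal H(p)$ depends linearly on $p$. We first find an integer point $p$ such that

$$w^T\mathcal H(p')\,w'=0\qquad\text{for all } p'\in\mathbf C^n \text{ and all } w,w'\in\ker\mathcal H(p). \tag{7}$$

We use a standard argument about spaces of matrices (cf. [11]). Start from $p=0$, and let $\rho$ denote the current rank of $\mathcal H(p)$. If (7) fails, then it fails for a unit vector $p'=e_i$ and some $w,w'$, which linear algebra finds.

Take a basis $U$ of a complement to the kernel, so that $\mathcal H(p)$ is nonsingular on $U$. Consider the minor of the bilinear form $\mathcal H(p+\lambda e_i)$ with rows $U\cup\{w\}$ and columns $U\cup\{w'\}$. It is a polynomial in $\lambda$ of degree at most $\rho+1\le n$. Its constant term is zero, and its linear coefficient is

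$$\det(\mathcal H(p)|_U)\cdot w^T\mathcal H(e_i)w'\ne0 .$$

So replacing $p$ by $p+\lambda e_i$ raises the rank for some $\lambda\in\{1,\dots,n\}$. After at most $n$ such steps (7) holds, and the entries of $p$ are at most $n^2$. The algorithm outputs $2\rho+1$.

Let $\ell=(\ell_1,\dots,\ell_\rho)$ be linear forms cutting out $\ker\mathcal H(p)$, and extend them to a coordinate system. By (7), every monomial of $f$ in these coordinates has degree at least two in the $\ell_i$. Thus $f=\ell^TY\ell$, and (1) gives $\operatorname{dc}(f)\le2\rho+1$.

It remains to show that $\rho\le4\mu$. At any zero $p_1$ of $f$, part (A) gives a subspace $W$ of codimension at most $\mu$ with $f$ vanishing on $p_1+W$. The quadratic form $\mathcal H(p_1)$ then vanishes on $W$, so its rank is at most $2\mu$ by (2). This is the Hessian bound of [19, 20], and it settles the case $f(p)=0$.

If $f(p)\neq0$, choose linear coordinates $(t,y)$ in which $p=(1,0)$ and

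$$f=f(p)\big(t^3+a(y)t+b(y)\big).$$

If $a$ and $b$ are identically zero, then $\rho=1$. Otherwise, for some $y$ this cubic in $t$ has two distinct roots $t_1,t_2$. Then $p$ is a linear combination of the zeros $(t_1,y)$ and $(t_2,y)$. By linearity of $\mathcal H$, we get $\rho\le4\mu$. In all cases

$$\mu\le\operatorname{dc}(f)\le2\rho+1\le8\mu+1\le9\mu ,$$

so the output approximates both measures within the factor 9. □

## 4 The certification problem

Here we turn small equations into short proofs of non-membership in an NP language.

**Proof of Theorem 1.3.** Let $\mathcal L$ be in NP. We give a Merlin–Arthur protocol for its complement. From the input word Arthur computes $H$, $s$, $m$ and $\Omega$ as in Section 2, with $d=3$ and $n=N+1$. Merlin sends coefficients in $\{1,\dots,\Omega\}$ for $q$ and $c$, which determine $f$. He also sends a circuit $C$ within the assumed polynomial size bound. Arthur checks two conditions:

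1. $C(f)\ne0$;
2. for all $a,b\ge1$ with $a+b=m-1$, the polynomial $C(u^TYv)$ is identically zero, where $u,Y,v$ have the sizes in (1) and their entries are linear forms with indeterminate coefficients.

Each check asks whether a circuit of polynomial size computes zero. This can be decided in randomized polynomial time with exponentially small error [17].

If the word is not in $\mathcal L$, Merlin can choose the coefficients so that $\underline{\operatorname{dc}}(f)>(1+\varepsilon)m$. The circuit supplied by the hypothesis satisfies the first condition, and by (1) it satisfies the second.

If the word is in $\mathcal L$, parts (B) and (E) show that $f=u^TYv$ with $a+b=m-1$, whatever coefficients Merlin chooses. So no circuit satisfies both conditions.

Hence $\mathrm{coNP}\subseteq\mathrm{MA}\subseteq\mathrm{AM}$, and the polynomial hierarchy collapses by [8]. □

## 5 Triple systems and the power of three layers

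It remains to construct the embedding. As in [9], the new entries are forced to be zeros, complements, copies or sums of the original ones.

**Proof of Theorem 1.4.** Begin with one vertex for each unknown. Each equation is treated separately, with new vertices of its own. Write the equation as $y_1+\dots+y_k=1$.

Introduce an anchor $a$. For $1\le i\le k$ introduce vertices $b_i,p_i,t_i,r_i$ and the **main triple** $\{p_i,t_i,r_i\}$. To **link** two vertices $u,u'$ means to introduce two further vertices $g,g'$ and the triples

$$\{u,u',g\},\qquad\{g,g',a\}.$$

Link the following $3k+1$ pairs:

$$(y_i,b_i),\ (b_i,t_i)\quad(1\le i\le k),\qquad (r_i,p_{i+1})\quad(1\le i<k),\qquad (a,p_1),\qquad(a,r_k).$$

The equation owns $a$ and these $k+2(3k+1)=7k+2$ triples. Every vertex lies in a triple. To lighten notation, we write the name of a vertex for its value in a packing.

First suppose that everything owned by the equation is tight. Since $a=1$, nonnegativity forces $g=g'=0$ in every link. So linked vertices have values adding up to 1. This gives

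$$b_i=1-y_i,\qquad t_i=y_i,\qquad p_1=r_k=0,\qquad p_{i+1}=1-r_i=p_i+t_i .$$

Thus $p_i=y_1+\dots+y_{i-1}$, and the last main triple gives $y_1+\dots+y_k=1$. This proves (a). It also shows that an exact packing is determined by its values on the unknowns.

Conversely, extend a nonnegative solution $y$ by

$$a=1,\quad g=g'=0,\quad b_i=1-y_i,\quad t_i=y_i,\quad p_i=\sum_{j<i}y_j,\quad r_i=\sum_{j>i}y_j .$$

All these values lie in $[0,1]$, and all triples and anchors are tight. The formulas are affine with integer coefficients, so (b) follows.

Finally, take an integer exact packing, and let $V_2$ be the set of vertices of value 1. The main triples are pairwise disjoint, and each has two vertices of value 0. Put one of these in $V_1$ and the other in $V_3$. Put the unknowns of value 0 and the vertices $b_i$ of value 0 in $V_1$.

Only the vertices $g,g'$ remain, and each belongs to a single link. In the link of $u,u'$, exactly one of $u,u'$ lies in $V_2$, and the other lies in one of the outer layers $V_1,V_3$. Put $g'$ in that outer layer and $g$ in the opposite one. Since $a\in V_2$, both triples of the link now meet all three layers. This gives a layering and proves (c). □
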